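\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathscr L}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CI}{\mathcal I}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
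\newcommand{\CU}{\mathcal U}
\newcommand{\sL}{\mathsf L}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\setlist{noitemsep,topsep=4pt}

\title{Starting subcritical SPDEs at their natural regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The black box theorem of Bruned, Chandra, Chevyrev and Hairer needs, besides subcriticality and the convergence of the BPHZ model, two hypotheses that control the equation at the initial time. We give a local solution theory which needs neither. When the value at time zero is replaced by a linear, frequency-dependent time average, the system is well posed for all data in every scaling-subcritical H\"older space. These data account for all limits of renormalised solutions that are bounded in that space, and a solution persists for as long as it stays bounded there. For $\Phi^4_{4-\delta}$ this gives data in $\CC^\eta$ for every $\eta>-1$.

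For smooth data we also solve the usual Cauchy problem, after adding a non-anticipative correction to the datum. An example driven by white noise shows that the correction must depend on the datum, so that the original statement is false without its two hypotheses.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study the initial value problem for systems of singular stochastic PDEs
\begin{equation}\label{e:spde}
\partial_t u_\ft=\LL_\ft u_\ft+\sum_{\fl}F^\fl_\ft(\mathbf u)\,\xi_\fl
\end{equation}
on $\R_+\times\T^d$. Here $\mathbf u$ lists the components of $u$ and their derivatives, and the sum includes a term with $\xi_{\mathbf 0}=1$. Building on \cite{Hai14,BHZ19,CH16}, Bruned, Chandra, Chevyrev and Hairer proved a black box theorem for such systems \cite[Thm~2.22]{BCCH}. Once explicit counterterms are added, the solutions driven by mollified noises converge, provided that they start from $\psi+\CS^-_\eps(\xi)(0)$. The function $\CS^-_\eps(\xi)$ is a stationary polynomial expression in the noise, and $\psi$ ranges over a H\"older space $\CC^{\mathrm{ireg}}$.

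Besides subcriticality and a condition on the linear part, that theorem has two groups of hypotheses. Assumptions~2.15 and~2.16 of \cite{BCCH} make the renormalised models converge. Assumptions~2.6 and~2.13 allow the right-hand side to be cut off at $t=0$. The second group has two costs.

First, it excludes many subcritical systems. An example is the $\Phi^4_3$ equation with a temperature coupled to the field,
\begin{equation}\label{e:temp}
\partial_t\Phi=\Delta\Phi-\Phi^3+\sigma(\theta)\xi\;,\qquad \partial_t\theta=\Delta\theta+\Phi\;,
\end{equation}
where $\xi$ is space-time white noise on $\R\times\T^3$. Second, it restricts the data. For $\Phi^4_{4-\delta}$ one needs $\psi\in\CC^\eta$ with $\eta>(-\frac23)\vee(-\delta)$, although the solution has regularity just below $-1+\frac\delta2$ and the scaling-critical exponent is $-1$.

Neither restriction can simply be deleted. The deterministic cubic heat equation exhibits norm inflation in $\CC^\eta$ for $\eta\le-\frac23$ \cite{COW22}. We prove in Proposition~\ref{p:counter} that \cite[Thm~2.22]{BCCH} fails without Assumptions~2.6 and~2.13, even for constant $\psi$ and for an arbitrary choice of $\CS^-_\eps$. The way in which data are prescribed therefore has to change.

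The obstruction is easy to locate. By subcriticality, the nonlinearity is a small perturbation at each scale. But its low-frequency part need not be integrable in time near $t=0$, and at finitely many scales nothing goes wrong. We therefore integrate each spatial frequency from its own parabolic time scale, both forwards and backwards, rather than from $0$. This amounts to prescribing a linear functional $\Tr_N u$ which agrees with $u(0)$ on solutions of the linear equation. Our main result, Theorem~\ref{t:main}, is that this problem is well posed in the whole subcritical range. Theorem~\ref{t:cauchy} treats the usual Cauchy problem for smooth data, by switching the nonlinearity on during a short time before $0$. In both cases we continue solutions from a thin layer of their past, so that they never have to be evaluated on a time slice.

\subsection{Relation to earlier work}

The algebraic part of \cite{BCCH} was simplified and extended in \cite{BB21}, and \cite{HS24,BH23} gave new criteria for the convergence of models. These works leave the initial time aside, and we use the algebraic and probabilistic parts of the theory as they stand. Duch \cite{Duc21} covers polynomial equations with additive noise in the full subcritical regime, for data close to equilibrium. The articles \cite{CCHS22,CCHS24} deal with very rough multiplicative noise and with restarting for the Yang--Mills equations, by means of stochastic estimates specific to those equations. Chevyrev and Mirsajjadi \cite{CM24,CM26} reach the whole subcritical range for deterministic equations with suitable random data. Sauer and Steele \cite{SS26} treat the critical endpoint $L^\infty$ for the generalised KPZ equation, which our results do not cover.

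Several of our tools have precedents. Trading short times for small scales is the basis of \cite{Kup16,Duc21}. Local notions of solution and scale-dependent estimates for modelled distributions appear in \cite{CMW23,BOS25,CG25}, and Lemma~\ref{l:interior} is in the spirit of their a priori bounds. The ambiguity of reconstruction at a boundary was analysed in \cite{GH19}. Integrating some modes forwards and others backwards is the Lyapunov--Perron method, and adiabatic switching is borrowed from quantum field theory.

We do not weaken the conditions for the convergence of models. Nor do we prove the Markov property with respect to time slices, which is listed as open in \cite{CM26}. Corollary~\ref{c:memory} gives a version with arbitrarily thin time layers.

\subsection{Outline of the paper}

Section~\ref{s:black} states the results and gives applications. Section~\ref{s:scale} recalls what we need from regularity structures and derives three estimates at a fixed scale. Section~\ref{s:cont} proves uniqueness, the blow-up criterion and stability away from the initial time. Section~\ref{s:initial} deals with the initial time and completes the proofs. The counterexample is in Appendix~\ref{s:counter}. Statements of \cite{BCCH} are numbered as in its corrected arXiv version.

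\section{A black box theorem at natural regularity}\label{s:black}

\subsection{Preliminary notation}

Fix $d\ge1$ and a scaling $\fs=(\beta,\bar\fs)$ of $\R\times\R^d$ with positive integer entries. Distances $|z|=\max_i|z_i|^{1/\fs_i}$, degrees $|k|$ of multi-indices and H\"older spaces all refer to this scaling. We set
\[
I_r(t_0)=(t_0-r^\beta,t_0+r^\beta)\;,\qquad r_n=2^{-n}\;,\qquad \ell_n=r_n^\beta\;.
\]
A test function $\phi^r_z$ is the $L^1$-normalised rescaling, to the ball of radius $r$ about $z$, of a function $\phi$ supported in the unit ball and of norm at most one in $\CC^q$. The exponent $q$ is large and fixed. For an open time interval $J$ and $a>0$, let $\|u\|_{a;J}$ be the $\CC^a$ norm of $u$ on $J\times\T^d$. For $a<0$, let
\[
\|u\|_{a;J}=\sup\big\{r^{-a}|u(\phi^r_{(t,x)})|\,:\,r\le1,\ I_{2r}(t)\subset J\big\}\;.
\]

Fix $\omega\in\CC_c^\infty((-1,1))$ equal to one near $[-2^{-\beta},2^{-\beta}]$, and put $\omega_r(t)=\omega((t-t_0)/r^\beta)$, with a centre $t_0$ given by the context. We write $\omega^n$ for the restriction to $t>0$ of $\omega_{r_n}$ centred at $0$. Fix an even $\varphi\in\CC_c^\infty(\R^d)$ equal to one near the origin, and let $\sS_n$ be the spatial Fourier multiplier $\varphi(r_n^{\bar\fs}D)$. Set $\sD^N_N=\sS_N$, and $\sD^N_n=\sS_n-\sS_{n-1}$ for $n>N$.

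\subsection{The class of equations}

The components $\ft$ and the noises $\fl$ range over finite sets. Each noise has a degree $|\fl|<0$, and $|\mathbf 0|=0$. As in \cite[Example~2.9]{BCCH}, we take $\LL_\ft=Q_\ft(\nabla)-1$, where $Q_\ft$ is a real polynomial, homogeneous of degree $\beta$, with $\operatorname{Re}Q_\ft(i\nu)<0$ for $\nu\ne0$. Terms of lower order can be put into $F$. We write $G$ for the causal Green's function of $\partial_t-\LL$.

Given exponents $a_\ft$ and a pair $o=(\fb,p)$, we write $u_o=\partial^pu_\fb$ and $a_o=a_\fb-|p|$. The following is the subcriticality condition of \cite[Def.~2.3]{BCCH}, with $a=\mathrm{reg}$.

\begin{assumption}\label{a:sub}
The exponents $a_\ft<\beta$ are not integers. Each $F^\fl_\ft$ is a finite sum of terms $g(\mathbf u)\prod_{o\in\alpha}u_o$. Here $g$ is a smooth function of finitely many $u_o$ with $a_o>0$, and $\alpha$ is a finite multiset of pairs $o$ with $a_o<0$ such that
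\begin{equation}\label{e:sub}
a_\ft<\beta+|\fl|+\sum_{o\in\alpha}a_o\;.
\end{equation}
\end{assumption}

We write $\CC^a=\bigoplus_\ft\CC^{a_\ft}(\T^d)$ and $\|u\|_J=\max_\ft\|u_\ft\|_{a_\ft;J}$. Let $\xi$ be a stationary noise. Let $\xi^\eps$ be its mollification at scale $\eps$ by a function $\rho$ supported in the unit ball, and let $Z_\eps$ be the BPHZ lift of $\xi^\eps$ to the regularity structure associated with $F$.

\begin{assumption}\label{a:bphz}
The models $Z_\eps$ converge in probability to a limit $Z$ that does not depend on $\rho$.
\end{assumption}

By \cite[Thm~2.15]{CH16}, as applied in \cite[App.~A.5]{BCCH}, this holds for the Gaussian noises of \cite[Def.~2.17]{BCCH} under Assumptions~2.15 and~2.16 of that article. The criteria of \cite{HS24,BH23} can be used instead. The renormalised equation is
\begin{equation}\label{e:ren}
\partial_tu_\ft=\LL_\ft u_\ft+F^\eps_\ft(\mathbf u)\;,\qquad F^\eps_\ft(\mathbf u)=\sum_{(\hat\fl,\mathfrak o)}(M_\eps F)^{(\hat\fl,\mathfrak o)}_\ft(\mathbf u)\,\xi^\eps_{\hat\fl}\;,
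\end{equation}
where $M_\eps F$ is the image of $F$ under BPHZ renormalisation, as in \cite[Thm~5.7]{BCCH}. Under \cite[Ass.~2.15]{BCCH} it takes the familiar form
\[
F^\eps_\ft=\sum_\fl F^\fl_\ft\,\xi^\eps_\fl+\sum_{|\tau|<0} c^\tau_\eps\,\frac{\Upsilon^F_\ft[\tau]}{S(\tau)}\;.
\]

\subsection{The averaged trace}

\begin{definition}
If $a_\ft>0$, we set $\Tr_Nu_\ft=u_\ft(0+)$. If $a_\ft<0$, we set
\begin{equation}\label{e:trace}
\Tr_Nu_\ft=-\sum_{n\ge N}\int_0^\infty\partial_t\omega^n(t)\;e^{-t\LL_\ft}\,\sD^N_nu_\ft(t)\,dt\;.
\end{equation}
\end{definition}

The function $-\partial_t\omega^n$ has integral one and compact support in $(\ell_{n+1},\ell_n)$. Each Fourier mode of \eqref{e:trace} is thus a finite sum, which makes sense for any distribution on $(0,\ell_N)\times\T^d$. Moreover $\Tr_N(e^{t\LL}\psi)=\psi$.

We measure data by $\|\psi\|_N=\max_\ft\|\psi_\ft\|_N$. Here $\|\psi_\ft\|_N$ is the $\CC^{a_\ft}$ norm if $a_\ft>0$, and $\sup_{n\ge N}r_n^{-a_\ft}\|\sD^N_n\psi_\ft\|_\infty$ otherwise. Each $\|\cdot\|_N$ is an equivalent norm on $\CC^a$, and $\|\psi\|_N\lesssim\|\psi\|_{\CC^a}$ uniformly in $N$. The next theorem therefore applies to every $\psi\in\CC^a$.

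\subsection{The local well-posedness theorems}

\begin{theorem}\label{t:main}
Suppose that Assumptions~\ref{a:sub} and~\ref{a:bphz} hold. There are a deterministic constant $C_0$ and, for each $M\ge1$, an almost surely finite random integer $N_*(M)$ with the following property. For every possibly random $N\ge N_*(M)$ and every $\psi$ with $\|\psi\|_N\le M$, there are a random time $T>\ell_{N-2}$ and a random distribution $u=\CS_N(\psi)$ on $(0,T)\times\T^d$, neither of which depends on $\rho$, such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item One has $\Tr_Nu=\psi$. The norm $\|u\|_{(0,T')}$ is finite for $T'<T$, and $\|u\|_{(0,T)}=\infty$ if $T<\infty$. Almost surely, $T$ is lower semicontinuous in $\psi\in\CC^a$, and $u$ is continuous in $\psi$ for each norm $\|\cdot\|_{(0,T')}$.
\item With probability tending to one as $\eps\to0$, \eqref{e:ren} has exactly one maximal smooth solution $u_\eps$ on an interval $(0,T_\eps)$ with $T_\eps>\ell_{N-2}$, $\Tr_Nu_\eps=\psi$ and $\|u_\eps\|_{(0,\ell_{N-2})}\le C_0M$. For every random $T'<T$ and every $\delta>0$,
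\begin{equation}\label{e:conv}
\mathbf P\big(T_\eps>T',\ \|u_\eps-u\|_{(0,T')}\le\delta\big)\to1\;.
\end{equation}
\end{enumerate}
There are no other bounded limits, in the following sense.
\begin{enumerate}[label=\upshape(\roman*),resume]
\item On the event that $Z_{\eps_k}\to Z$, let $v_k$ be any maximal smooth solutions of \eqref{e:ren} with $\eps=\eps_k$. Suppose that they are defined on $(0,\delta)$, are bounded in $\|\cdot\|_{(0,\delta)}$, and converge there to $v$ as distributions. Then, for all large $N$, $v$ is the restriction of $\CS_N(\Tr_Nv)$, and $v_k$ converges to $\CS_N(\Tr_Nv)$ up to its lifetime.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\mathrm{ireg}$ satisfies \cite[Ass.~2.6]{BCCH} and $\mathrm{ireg}(o)>0$ whenever $\mathrm{reg}(o)>0$, then $a=\mathrm{reg}\wedge\mathrm{ireg}$ satisfies \eqref{e:sub}. Indeed, for each $\alpha$, either $a=\mathrm{reg}$ on $\alpha$, or the right-hand side of \eqref{e:sub} is at least $\beta+n_\ft>\mathrm{ireg}(\ft)$ in the notation used there. So these exponents remain available, although the data are parametrised differently. If all $a_\ft$ are positive, Theorem~\ref{t:main} concerns the usual Cauchy problem.
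\end{remark}

The trace looks ahead by a time $\ell_N$, so $\CS_N(\psi)$ need not be adapted. For regular data we can avoid this. Let $\gamma_\ft=\gamma+a_\ft$, where $\gamma$ is a large constant fixed in Section~\ref{s:setting}, and let $\CC^\gamma=\bigoplus_\ft\CC^{\gamma_\ft}(\T^d)$.

\begin{theorem}\label{t:cauchy}
Suppose that Assumptions~\ref{a:sub} and~\ref{a:bphz} hold. For $\psi\in\CC^\gamma$ and $\lambda\in(0,1]$ there are an event $\Omega_{\lambda,\psi}$, determined by $Z$ at negative times, and random functions $\Theta_\eps(\lambda,\psi)\in\CC^\gamma$, determined by $\xi^\eps$ at negative times, such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item Almost surely, $\Omega_{\lambda,\psi}$ occurs for all small $\lambda$, uniformly over bounded sets of $\psi$.
\item On $\Omega_{\lambda,\psi}$, the classical solution of \eqref{e:ren} with initial value $\psi+\Theta_\eps(\lambda,\psi)$ converges in the sense of \eqref{e:conv}. Its limit $u$ has a lifetime $T>0$ and does not depend on $\rho$.
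\item The blow-up criterion and the continuity statements of Theorem~\ref{t:main}\textup{(i)} hold, now for $\psi\in\CC^\gamma$.
\end{enumerate}
\end{theorem}

The correction $\Theta_\eps$ is the Duhamel term accumulated while the nonlinearity is switched on during $[-\lambda^\beta,0]$; see \eqref{e:theta}. Every solution that is defined across time zero arises in this way, by Proposition~\ref{p:switch}(c). Unlike the correction of \cite{BCCH}, ours depends on $\psi$. This cannot be avoided.

\begin{proposition}\label{p:counter}
Let $\xi$ be space-time white noise on $\R\times\T^4$. The system
\begin{equation}\label{e:counter}
\partial_tv=\Delta v\;,\qquad\partial_tw=\Delta w+v\xi\;,\qquad\partial_ty=\Delta y+w^2
\end{equation}
satisfies all hypotheses of \cite[Thm~2.22]{BCCH} except Assumptions~2.6 and~2.13. Let $\rho\ge0$, and take any constants $c^\tau_\eps$ and any random smooth functions $\Theta_\eps$. Then the renormalised solutions with initial values $(b,0,0)+\Theta_\eps$, for $b\in\{-1,0,1\}$, cannot all converge in probability, as distributions, up to an almost surely positive time.
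\end{proposition}

Our last result says that the solutions forget everything before an arbitrarily thin layer of their past.

\begin{corollary}\label{c:memory}
Let $u$ be given by Theorem~\ref{t:main} or~\ref{t:cauchy}, and let $0<t_1<t_2$. On the event $\{T>t_2\}$, the time $T$ and the restriction of $u$ to $(t_1,T)$ are almost surely measurable functions of $u|_{(t_1,t_2)}$ and $\xi|_{(t_1,\infty)}$.
\end{corollary}

\subsection{Applications}

\paragraph{The $\Phi^4_{4-\delta}$ model.} Assumption~\ref{a:bphz} holds by \cite[Sec.~2.8.2]{BCCH}, and \eqref{e:sub} holds for every $a\in(-1,-1+\frac\delta2)$ if $|\fl|$ is close enough to $-3+\frac\delta2$. Theorem~\ref{t:main} thus accepts all $\psi\in\CC^\eta$ with $\eta>-1$. The same linear space contains the traces of the solution at all later times. A solution can only cease to exist if its space-time $\CC^a$ norm diverges for every $a>-1$.

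The threshold is optimal already for $\xi=0$. By the maximum principle, every smooth solution on $(0,T)$ then satisfies $|u|\le(2t)^{-1/2}$. Hence $\|\sD^N_n\Tr_Nu\|_\infty\le C2^n$ with a universal $C$. For $\eta\le-1$, some $\psi\in\CC^\eta$ is therefore not the trace of any solution, whatever $N$ is.

\paragraph{Rough multiplicative noise.} Assumptions~2.6 and~2.13 of \cite{BCCH} both fail as soon as a noise with $|\fl|\le-\beta$ has a non-constant coefficient. Consider \eqref{e:temp}, with $|\fl|=-\frac52-\kappa$ for a small $\kappa>0$. Then \eqref{e:sub} holds with $a_\theta=\frac12$ and any $a_\Phi\in(-1,-\frac12-\kappa)$. All trees with an edge have degree at least $-\frac32-3\kappa$, which gives Assumptions~2.15 and~2.16 of \cite{BCCH}. Both of our theorems apply.

\section{Modelled distributions at a fixed scale}\label{s:scale}

\subsection{Set-up of the regularity structure}\label{s:setting}

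Take a complete normal rule $R$ which is obeyed by $F$ and is subcritical for the exponents $a_\ft$, as in \cite[App.~A.5]{BCCH}. We include in $R(\ft)$ the node type of the linear term $u_\ft$. We work in the reduced regularity structure generated by $R$, which is a sector of the extended structure used in \cite{BCCH}. A model is an element of the closure of the smooth admissible models. Sufficiently regular functions are identified with their Taylor jets, which take values in the polynomial sector $\bar\CT$.

By \cite[Lem.~3.18]{BCCH}, there are sectors $\tilde\CT_\ft$ and $\CT_\ft=\bar\CT\oplus\CI_\ft\tilde\CT_\ft$ for the two sides of the $\ft$-th equation. The first is stable under multiplication by polynomials, and its degrees are at least $a_\ft-\beta$.

Let $\mathcal O_*$ consist of the pairs $(\fb,0)$ and of the pairs on which $F$ depends. Fix $\gamma$ large enough for \cite[Thm~5.7]{BCCH}, with $\gamma_\ft>\beta$ and $\gamma_\ft\notin\mathbf Z$. For an open interval $J$, let $\CU(J)$ be the space of tuples $U_\ft\in\CD^{\gamma_\ft}_{\mathrm{loc}}(\CT_\ft)$ on $J\times\T^d$. Let $\tilde\CU(J)$ be the space of tuples $f_\ft\in\CD^{\gamma_\ft-\beta}_{\mathrm{loc}}(\tilde\CT_\ft)$. For $o=(\fb,p)\in\mathcal O_*$, the abstract derivative $U_o=\mathscr D^pU_\fb$ has order $\gamma+a_o$. It takes values in a sector of regularity $a_o\wedge0$, which is function-like if $a_o>0$.

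We use the following known facts. The operations in (F1)--(F3) are jointly continuous in the model and the modelled distributions.
\begin{enumerate}[label=(F\arabic*)]
\item \emph{Reconstruction} \cite[Thm~3.10, Props~3.28 and~3.29, Lem.~6.7]{Hai14}. For $f\in\CD^{\gamma'}$ with $\gamma'>0$, one has $|(\CR f-\Pi_zf(z))(\phi_z^r)|\lesssim r^{\gamma'}$, with a constant proportional to the norm of $f$ in the ball of radius $2r$ about $z$. The map $\CR$ is local and commutes with multiplication by smooth functions. A $\bar\CT$-valued $f$ is the jet of $\CR f$.
\item \emph{Nonlinearities} \cite[Thms~4.7 and~4.16]{Hai14}, \cite[Prop.~3.11]{HP15}, \cite[Lem.~3.19]{BCCH}. Multiplication is bounded from $\CD^{\gamma+\alpha_1}_{\alpha_1}\times\CD^{\gamma+\alpha_2}_{\alpha_2}$ to $\CD^{\gamma+\alpha_1+\alpha_2}_{\alpha_1+\alpha_2}$, where subscripts denote the regularity of the sector. Composition with smooth functions is locally Lipschitz on $\CD^\gamma$ for function-like sectors. The lift $F_\ft(U)=\sum_\fl F^\fl_\ft(U)\Xi_\fl$, truncated below degree $\gamma_\ft-\beta$, acts pointwise and maps $\CU(J)$ to $\tilde\CU(J)$.
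\item \emph{Integration} \cite[Thm~5.12, Lem.~7.3]{Hai14}. There is a linear map $\CP$ from compactly supported elements of $\tilde\CU(\R)$ to $\CU(\R)$, bounded on bounded time intervals, such that $\CP f-\CI f$ is $\bar\CT$-valued and $\CR\CP f=G*\CR f$.
\item \emph{Renormalisation} \cite[Thm~3.25 and the proof of Thm~5.7]{BCCH}. For the model $Z_\eps$, if $U\in\CU(J)$ and $U-\CI F(U)$ is $\bar\CT$-valued, then $\CR F(U)=F^\eps(\mathbf u)$ with $u=\CR U$. Moreover, $M_\eps F$ obeys $R$ \cite[Lem.~3.22]{BCCH}.
\end{enumerate}
By (F1) and (F3), $\CP$ is causal: if $f$ vanishes before some time, then so does $\CP f$.

\begin{definition}
We write $\sL U=f$ on $J$ if, on $J\times\T^d$, the difference $U-\CI f$ is $\bar\CT$-valued and $(\partial_t-\LL)\CR U=\CR f$. A \emph{solution} on $J$ is an element $U\in\CU(J)$ with $\sL U=F(U)$. We always write $u=\CR U$.
\end{definition}

Note that $\sL\CP f=f$. Suppose that $\sL U=f$ on $J$, and that $\sigma\in\CC_c^\infty(J)$ equals one on an open interval $J'$. Then
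\begin{equation}\label{e:duhamel}
U=\CP[\sigma f]+G*(\sigma'u)\qquad\text{on }J'\;.
\end{equation}
Indeed, the difference of the two sides is $\bar\CT$-valued on $J'$, and its reconstruction vanishes there because $\sigma u=G*(\sigma\CR f+\sigma'u)$.

We also need the more general right-hand side
\[
\sF(U)=\chi F(U)+E\;,
\]
where $\chi$ is a smooth function of time and $E_\ft\in\CC^{\gamma_\ft-\beta}$. From now on $K$ bounds the norms of the model and of $E$ in the bounded time region under consideration. It also bounds $r^{j\beta}|\chi^{(j)}|$ for $j\le\gamma+1$, at the scales $r$ that occur. Constants may depend on $K$ unless we say otherwise.

\subsection{Scaled norms}

For $f\in\CD^{\gamma'}$ and $r\le1$, let
\[
\tn f_{r;J}=\sup_{\alpha<\gamma'}\sup_z r^\alpha|f(z)|_\alpha+\sup_{\alpha<\gamma'}\sup_{0<|z-\bar z|\le r}r^{\gamma'}\frac{|f(z)-\Gamma_{z\bar z}f(\bar z)|_\alpha}{|z-\bar z|^{\gamma'-\alpha}}\;,
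\]
where $z,\bar z\in J\times\T^d$. We omit $J$ when $J=\R$. For $U\in\CU(J)$, set
\[
\sN_r(U;J)=\max_{o\in\mathcal O_*}r^{-(a_o\wedge0)}\tn{U_o}_{r;J}\;,\qquad [U]_{r;J}=\max_\ft r^{-a_\ft}\tn{U_\ft}_{r;J}\;.
\]
Since $\tn{\mathscr D^pU_\fb}_{r;J}\lesssim r^{-|p|}\tn{U_\fb}_{r;J}$, we have $\sN_r\lesssim[\,\cdot\,]_r$. We record five elementary properties.
\begin{enumerate}[label=(N\arabic*)]
\item In a sector of regularity $\alpha\le0$, one has $\tn f_{r';J}\le(r'/r)^\alpha\tn f_{r;J}$ for $r'\le r$. Hence $\sN_r$ is nondecreasing in $r$.
\item Increments over distances at least $cr$ are controlled by the first term of the norm. So comparable scales give comparable norms, and the norm on $J$ is comparable to the supremum of the norms on subintervals of length $cr^\beta$. For the same reason, $\tn f_{1;J}\lesssim r^{-\gamma'}\tn f_{r;J}$.
\item If $J$ has length $O(r^\beta)$ and $f$ vanishes on one time slice of $J$, then $\tn f_{r;J}\lesssim r^{\gamma'}\tn f_{1;J}$. To see this, compare $f(z)$ with its value on that slice.
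\item By Taylor's formula, a smooth function with $|\partial^kg|\lesssim r^{-|k|}$ has $\tn g_{r;J}\lesssim1$. A tuple with $|\partial^kg_\ft|\lesssim r^{(a_\ft-|k|)\wedge0}$ has $\sN_r(g;J)\lesssim1$.
\item By (F1) and (N2), in a sector of regularity $\alpha\le0$ one has $|\CR f(\phi^{r'}_z)|\lesssim(r'/r)^\alpha\tn f_{r;J}$ for $r'\le r$, if the test function is supported at distance $\gtrsim r'$ from the ends of $J$. If $a_\ft>0$, the truncation of $U_\ft$ below degree $a_\ft$ is $\bar\CT$-valued, so that $\|\CR U_\ft\|_{a_\ft;J}\lesssim r^{-a_\ft}\tn{U_\ft}_{r;J}$.
\end{enumerate}

\subsection{Three estimates}

Fix $\kappa>0$ so small that $a_\ft+\kappa$ has the sign of $a_\ft$, is less than $\beta$, and is less than the right-hand side of \eqref{e:sub} for every term of $F_\ft$.

\begin{lemma}\label{l:F}
If $\sN_r(U;J)\le M$ and $\sN_r(\bar U;J)\le M$, then
\[
\tn{\sF_\ft(U)}_{r;J}\le C(M)\,r^{a_\ft+\kappa-\beta}\;,\qquad
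\tn{\sF_\ft(U)-\sF_\ft(\bar U)}_{r;J}\le C(M)\,r^{a_\ft+\kappa-\beta}\,\sN_r(U-\bar U;J)\;.
\]
\end{lemma}

\begin{proof}
Let $\delta_r\tau=r^{|\tau|}\tau$, and let $r\cdot z$ denote the scaled dilation. Put $f^{(r)}(z)=\delta_rf(r\cdot z)$ and $\Gamma^{(r)}_{z\bar z}=\delta_r\Gamma_{r\cdot z,r\cdot\bar z}\delta_r^{-1}$. Then $\Gamma^{(r)}$ obeys the same bounds as $\Gamma$, and $\tn f_{r;J}$ is the usual norm of $f^{(r)}$ with respect to $\Gamma^{(r)}$. The map $f\mapsto f^{(r)}$ commutes with products and with compositions. The bounds of (F2) therefore hold for $\tn\cdot_{r;J}$, uniformly in $r$.

Consider a term $g(U)\prod_{o\in\alpha}U_o\,\Xi_\fl$. Its factors have norms at most $C(M)$, $Mr^{a_o}$ and $r^{|\fl|}$ respectively. By \eqref{e:sub}, the product has order at least $\gamma_\ft-\beta$ and norm at most $C(M)r^{a_\ft+\kappa-\beta}$. For the difference, replace one factor at a time. Finally, $\chi$ and $E$ have bounded norms at scale $r$, and $a_\ft+\kappa-\beta<0$.
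\end{proof}

\begin{lemma}\label{l:P}
Let $c\ge1$. If $f\in\tilde\CU(\R)$ vanishes outside $I_r(t_0)$, then $\tn{\CP f_\ft}_{r;I_{cr}(t_0)}\lesssim_c r^\beta\tn{f_\ft}_r$.
\end{lemma}

\begin{proof}
By (F3) and (N2), $\tn{\CP f_\ft}_{1;I_{2cr}(t_0)}\lesssim r^{\beta-\gamma_\ft}\tn{f_\ft}_r$. By causality, $\CP f$ vanishes before $t_0-r^\beta$. Now apply (N3).
\end{proof}

\begin{lemma}\label{l:symbol}
Let $\zeta$ be a distribution which vanishes outside $I_r(t_0)$ and satisfies $|\zeta(\phi^r_z)|\le A$ for all test functions at scale $r$. Let $cr\le R\le1$. Let $p(s,\nu)$ be a symbol such that, for $s$ within $cr^\beta$ of the time support of $\zeta$,
\[
|\partial_s^j\partial_\nu^mp(s,\nu)|\lesssim r^{-j\beta}R^{|m|}(1+R|\nu|)^{-i}\qquad\text{for all }i,j,m\;.
\]
Then $\|\int p(s,D)\zeta(s)\,ds\|_\infty\lesssim r^\beta A$. In particular, if $t$ lies at distance $R^\beta$ to the right of the support of $\zeta$, then
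\begin{equation}\label{e:tail}
|\partial^k(G*\zeta)(t,x)|\lesssim r^\beta A\,R^{-|k|}\;.
\end{equation}
\end{lemma}

\begin{proof}
Regard $\zeta$ as periodic on $\R^d$. The $k$-th derivative of the kernel of $p(s,D)$ is bounded by a multiple of $r^{-|k|}R^{-|\bar\fs|}(1+|y|/R)^{-|\bar\fs|-1}$, where $|\bar\fs|=\sum_i\bar\fs_i$. A partition of unity writes this kernel, near the support of $\zeta$, as a combination of test functions at scale $r$. The absolute values of the coefficients add up to $O(r^\beta)$. For \eqref{e:tail}, take the symbol of $R^{|k|}\partial^ke^{(t-s)\LL}$, which is admissible by ellipticity.
\end{proof}

\section{Continuation of solutions}\label{s:cont}

In this section a solution means a solution of $\sL U=\sF(U)$.

\subsection{A local fixed point and uniqueness}

\begin{lemma}\label{l:fix}
Let $V\in\CU(I_r)$, with $I_r=I_r(t_0)$, satisfy $\sN_r(V;I_r)\le M$. If $r$ is small enough in terms of $M$ and $K$, then $A\mapsto\CP[\omega_r\sF(V+A)]$ is a $\frac12$-contraction of the unit ball of $[\,\cdot\,]_{r;I_r}$. Its fixed point depends continuously on $V$, $E$ and the model.
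\end{lemma}

\begin{proof}
By Lemmas~\ref{l:F} and~\ref{l:P}, both the size of the image and the Lipschitz constant are at most $C(M)r^\kappa$. Each Picard iterate is continuous in the data by (F2) and (F3), and the iterates converge uniformly in the data.
\end{proof}

\begin{lemma}\label{l:unique}
Let $U,\bar U\in\CU(J)$ satisfy $\sL(\bar U-U)=\sigma(F(\bar U)-F(U))$ for a smooth function $\sigma$ of time. If they agree near the left end of $J$, then they agree on $J$.
\end{lemma}

\begin{proof}
Let $D=\bar U-U$, and suppose that $D$ vanishes before $t_0\in J$. We show that it vanishes for a little longer. Centre the cutoffs at $t_0$, and let $I^-=I_r\cap\{t<t_0+(r/2)^\beta\}$. Set
\[
A_0=\CP[\omega_r\sigma(F(\bar U)-F(U))]\;,\qquad \Psi(A)=\CP[\omega_r\sigma(F(U+A)-F(U))]\;.
\]
By \eqref{e:duhamel} and causality, $A_0=D$ on $I^-$. By (N1), $\sN_r(U;I_r)$ and $\sN_r(\bar U;I_r)$ stay bounded as $r\to0$. For small $r$, Lemmas~\ref{l:F} and~\ref{l:P} thus give $[A_0]_{r;I_r}\le1$, and $[\Psi(A)]_{r;I_r}\le\frac12[A]_{r;I_r}$ on the unit ball. Hence $\Psi^j(A_0)\to0$. On the other hand, if $A=D$ on $I^-$, then causality gives $\Psi(A)=A_0=D$ on $I^-$. So $D=0$ on $I^-$.
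\end{proof}

\subsection{An interior estimate}

The next lemma bounds a solution, as a modelled distribution, by the H\"older norm of its reconstruction.

\begin{lemma}\label{l:interior}
For all $M$ and $c>0$ there are $M'$ and $r_*>0$ with the following property. Let $U$ be a solution on $J$ with $\|u\|_J\le M$. If $r\le r_*$ and $J'\subset J$ is at distance at least $cr^\beta$ from the complement of $J$, then $\sN_r(U;J')\le M'$.
\end{lemma}

\begin{proof}
Fix an open interval $J_0$ with compact closure in $J$. For dyadic $r$, let
\[
y(r)=\sup\big\{\sN_r(U;I_{r/4}(t_0))\,:\,I_{2r}(t_0)\subset J_0\big\}\;.
\]
For such a $t_0$, apply \eqref{e:duhamel} with $\sigma=\omega_r$. Only the earlier half of $\omega_r'$ contributes on $I_{r/4}(t_0)$, and it is supported at a time distance $\gtrsim r^\beta$ from that interval. Hence, on $I_{r/4}(t_0)$,
\begin{equation}\label{e:past}
|\partial^kG*(\omega_r'u_\ft)|\lesssim Mr^{(a_\ft-|k|)\wedge0}\;.
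\end{equation}
For $a_\ft<0$ this is \eqref{e:tail} with $A\lesssim Mr^{a_\ft-\beta}$. For $a_\ft>0$ it is the usual smoothing estimate for $e^{t\LL}$ on $\CC^{a_\ft}(\T^d)$. By (N4) and Lemmas~\ref{l:F} and~\ref{l:P},
\[
\sN_r(U;I_{r/4}(t_0))\le C_1M+r^\kappa\,\Phi\big(\sN_r(U;I_r(t_0))\big)
\]
for an increasing function $\Phi$.

If $t\in I_r(t_0)$, then $I_r(t)\subset I_{2r}(t_0)\subset J_0$, so $t$ competes in the definition of $y(r/2)$. By (N2), $\sN_r(U;I_r(t_0))\le C_2\,y(r/2)$. Thus
\[
y(r)\le C_1M+r^\kappa\,\Phi(C_2\,y(r/2))\;.
\]
By (N1), $\sup_ry(r)\le\sN_1(U;J_0)<\infty$. So $y(r)\le C_1M+1$ for all sufficiently small $r$. Choose $r_*$ with $r_*^\kappa\Phi(C_2(C_1M+1))\le1$. Induction from small to large scales then gives $y(r)\le C_1M+1$ for every dyadic $r\le r_*$. This bound does not depend on $J_0$. To conclude, use it at a dyadic scale that is a small fixed fraction of $r$, and apply (N2).
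\end{proof}

\subsection{Blow-up and stability}

\begin{proposition}\label{p:cont}
Every solution on an interval $(t_-,t_+)$ has a unique maximal extension to an interval $(t_-,T)$.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $T<\infty$, then $\|u\|_{(T-\delta,T)}=\infty$ for every small $\delta>0$.
\item Let $U_k$ be maximal solutions for models $Z_k\to Z$ and sources $E_k\to E$, with lifetimes $T_k$. If $U_k\to U$ locally on $(t_-,t_+)$, then $\liminf T_k\ge T$ and $U_k\to U$ locally on $(t_-,T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness is Lemma~\ref{l:unique}. Both remaining claims follow from one restarting procedure. Centre all cutoffs at $t_0$. Suppose that $U$ is a solution on $(t_0-(8r)^\beta,b)$, with $t_0-(r/2)^\beta\le b\le t_0$. On $I_r$, define
\[
V=\CP\big[\mathbf 1_{t<t_0}(\omega_{4r}-\omega_r)\,\sF(U)\big]+G*\big(\mathbf 1_{t<t_0}\,\omega_{4r}'\,u\big)\;.
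\]
Both cutoffs are smooth and have compact support in the interval on which $U$ is defined.

Suppose that Lemma~\ref{l:fix} applies to $V$, and let $\tilde U=V+\CP[\omega_r\sF(\tilde U)]$ be the resulting element of $\CU(I_r)$. Then
\[
\sL\tilde U=\mathbf 1_{t<t_0}(1-\omega_r)\,\sF(U)+\omega_r\,\sF(\tilde U)\qquad\text{on }I_r\;.
\]
Near the left end of $I_r$, we have $\tilde U=V=U$ by causality and \eqref{e:duhamel}. On $I_r\cap\{t<b\}$, we have $\sL(\tilde U-U)=\omega_r\chi(F(\tilde U)-F(U))$. So $\tilde U=U$ there, by Lemma~\ref{l:unique}. Since $\omega_r=1$ near the closure of $I_{r/2}$, the function $\tilde U$ extends $U$ to a solution up to time $t_0+(r/2)^\beta$.

Now let $b=t_0$, and suppose that $\|u\|_{(t_0-\delta,t_0)}<\infty$. Lemma~\ref{l:interior} bounds $\sN_r(U;\cdot)$ on the support of the first cutoff, uniformly over small $r$. Lemmas~\ref{l:F} and~\ref{l:P}, together with the bound \eqref{e:past}, show that $\sN_r(V;I_r)$ stays bounded as $r\to0$. Lemma~\ref{l:fix} therefore applies for small $r$. Taking $t_0=T$ proves (a).

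For (b), let $t_0$ be the supremum of the times $t\le T$ such that $\liminf T_k\ge t$ and $U_k\to U$ locally on $(t_-,t)$. Suppose that $t_0<T$. Then $u$ has finite norm near $t_0$ by (N5), and we can fix $r$ as above. The function $V$ involves $U$ only on a compact subset of $(t_-,t_0)$. So $V_k$ is defined for large $k$, and $V_k\to V$. By Lemma~\ref{l:fix}, $\tilde U_k\to\tilde U$. Convergence thus holds beyond $t_0$, which is a contradiction.
\end{proof}

\section{The initial time and proof of the main theorems}\label{s:initial}

\subsection{Integration with vanishing trace}

Let $N$ be large and let $L\in\{N-3,N-1\}$. The intervals $B_n=(\ell_{n+2},\ell_n)$, $n\ge L$, cover $(0,\ell_L)$. For $\theta\in\R$, set
\[
\tn f^{\theta}=\sup_{n\ge L}r_n^{-\theta}\tn f_{r_n;B_n}\;.
\]

\begin{lemma}\label{l:sharp}
Fix a component $\ft$, and let $\theta\ne0$ have the sign of $a_\ft$. There is a linear map $\CP^\sharp$, independent of $\theta$, such that
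\[
\tn{\CP^\sharp f}^\theta\lesssim\tn f^{\theta-\beta}\;,\qquad \sL\CP^\sharp f=\omega^Lf\;,\qquad\Tr_N\CR\CP^\sharp f=0\;,
\]
with a constant independent of $N$. The map $\CP^\sharp$ preserves local convergence along sequences that are bounded in $\tn\cdot^{\theta-\beta}$, also when the model varies. If $\sL Y=f$ on $(0,\ell_N)$ and $\Tr_N\CR Y=\psi$, then
\begin{equation}\label{e:rep}
Y=e^{t\LL}\psi+\CP^\sharp f\qquad\text{on }(0,\ell_N)\;.
\end{equation}
\end{lemma}

\begin{proof}
Normalise $f$ so that $\tn f^{\theta-\beta}=1$. For $m\ge L$, put $f_m=(\omega^m-\omega^{m+1})f$ and $\zeta_m=\CR f_m$. These are supported in $B_m$. We have $\tn{f_m}_{r_m}\lesssim r_m^{\theta-\beta}$, and by (N5) the same bound holds for $|\zeta_m(\phi^{r_m}_z)|$. Define
\[
\CP^\sharp f=\sum_{m\ge L}g_m\;,\qquad g_m=\CP f_m-e^{t\LL}\psi_m\;,\qquad\psi_m=\Tr_N(G*\zeta_m)\;.
\]
Then $\sL g_m=f_m$ and $\Tr_N\CR g_m=0$. We estimate $g_m$ on $B_n$. By causality, $\CP f_m$ vanishes there if $m\le n-2$. By Lemma~\ref{l:P} and (N2), $\tn{\CP f_m}_{r_n;B_n}\lesssim r_m^\theta$ if $|m-n|\le4$.

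Suppose first that $a_\ft>0$, so that $\psi_m=0$. For $m\ge n+5$, the function $g_m$ is the jet of $G*\zeta_m$ on $B_n$. Then \eqref{e:tail} and (N4) give $\tn{g_m}_{r_n;B_n}\lesssim r_m^\theta$. The sum over $m\ge n-1$ is $O(r_n^\theta)$ because $\theta>0$.

Suppose now that $a_\ft<0$. Integrating by parts in \eqref{e:trace}, one mode at a time, gives
\[
\psi_m=\int e^{-s\LL}q(s,D)\zeta_m(s)\,ds\;,\qquad q(s,D)=\sum_{j\ge N}\omega^j(s)\,\sD^N_j\;.
\]
For $s\in B_m$, only indices $j\le m+1$ contribute. If $m>N$, then
\[
q(s,D)=\sS_{m-1}+\omega^m(s)\,\sD^N_m+\omega^{m+1}(s)\,\sD^N_{m+1}\;.
\]
If $m\le N$, there are at most two terms, whose scales are comparable to $r_m$. In either case $q$ is supported in frequencies $|\nu|\lesssim2^m$, and the symbol of $e^{-s\LL}q$ satisfies the hypothesis of Lemma~\ref{l:symbol} with $R=r=r_m$. Hence $\psi_m$ has frequencies $\lesssim2^m$ and $\|\psi_m\|_\infty\lesssim r_m^\theta$. It follows that $|\partial^ke^{t\LL}\psi_m|\lesssim r_m^{\theta-|k|}$, and so
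\[
\tn{g_m}_{r_n;B_n}\lesssim r_m^\theta\qquad\text{for }m\le n+4\;.
\]
These terms add up to $O(r_n^\theta)$ because $\theta<0$.

For $m\ge n+5$ we have $m>N$, and on $B_n$ the function $g_m$ is the jet of
\[
\int e^{(t-s)\LL}\big(1-q(s,D)\big)\zeta_m(s)\,ds\;.
\]
The symbol $1-q$ vanishes for $|\nu|\le c2^m$. By ellipticity, $e^{(t-s)\LL}(1-q)$ satisfies the hypothesis of Lemma~\ref{l:symbol} at scale $r_m$, with an extra factor $\exp(-c'2^{(m-n)\beta})$. The $k$-th derivatives of $g_m$ are therefore bounded by a multiple of $r_m^{\theta-|k|}\exp(-c'2^{(m-n)\beta})$. By (N4), these terms also add up to $O(r_n^\theta)$.

In both cases the series converges on each $B_n$, uniformly over bounded $f$ and bounded models. This gives the continuity statement and the identity $\sL\CP^\sharp f=\omega^Lf$. If $a_\ft<0$, the trace vanishes because each of its Fourier modes involves only a compact set of positive times. If $a_\ft>0$, it vanishes because $|\CR\CP^\sharp f|\lesssim r_n^\theta$ on $B_n$.

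Finally, the difference of the two sides of \eqref{e:rep} is the jet of a solution of the linear equation with zero trace. Each Fourier mode of this solution is a multiple of the corresponding mode of $e^{t\LL}$, and the multiple is the mode of the trace. So the difference vanishes.
\end{proof}

\subsection{The pathwise theorem}

In this subsection $\sF=F$.

\begin{theorem}\label{t:path}
There are constants $C_0,C_1\ge1$, independent of the model, such that
\begin{equation}\label{e:trbound}
\|\Tr_Nv\|_N\le C_1\|v\|_{(0,\ell_{N-2})}
\end{equation}
and the following holds. Let $M\ge1$, let $N$ be large enough in terms of $M$ and $K$, and let $\|\psi\|_N\le M$. Then there is exactly one solution $U$ on $(0,\ell_{N-2})$ with $\Tr_Nu=\psi$ and $\|u\|_{(0,\ell_{N-2})}\le C_0M$. Its maximal extension has a lifetime $T>\ell_{N-2}$.

Suppose that $Z_k\to Z$ and that $\psi_k\to\psi$ as distributions, with the same bounds $K$ and $M$. Then $\liminf T_k\ge T$, and $u_k-e^{t\LL}\psi_k\to u-e^{t\LL}\psi$ in $\|\cdot\|_{(0,T')}$ for every $T'<T$.
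\end{theorem}

\begin{proof}
The bound \eqref{e:trbound} is clear if $a_\ft>0$. If $a_\ft<0$, apply Lemma~\ref{l:symbol} to the $n$-th term of \eqref{e:trace}, with $\zeta=(\partial_t\omega^n)v_\ft$ and $A\lesssim r_n^{a_\ft-\beta}\|v\|_{(0,\ell_{N-2})}$. Each $\sD^N_j$ sees only boundedly many of these terms, all with $|n-j|\lesssim1$.

\emph{Existence.} Let $h=e^{t\LL}\psi$. The usual smoothing estimates give
\[
|\partial^kh_\ft|\lesssim Mr_n^{(a_\ft-|k|)\wedge0}\qquad\text{on }B_n\;,\quad n\ge N-3\;.
\]
For $a_\ft<0$ this follows by summing over the blocks $\sD^N_j\psi_\ft$. In particular $\sN_{r_n}(h;B_n)\lesssim M$, and $\|h\|_{(0,\ell_{N-2})}\le(C_0-1)M$ for a suitable $C_0$. Put
\[
[A]=\max_\ft\tn{A_\ft}^{a_\ft}\;,\qquad\Psi(A)=\CP^\sharp F(h+A)\;.
\]
If $[A],[\bar A]\le1$, then Lemma~\ref{l:F} on each $B_n$, followed by Lemma~\ref{l:sharp}, gives
\begin{equation}\label{e:gain}
\tn{\Psi(A)_\ft}^{a_\ft+\kappa}\le C(M)\;,\qquad\tn{\Psi(A)_\ft-\Psi(\bar A)_\ft}^{a_\ft+\kappa}\le C(M)\,[A-\bar A]\;.
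\end{equation}
Since $\tn\cdot^{a_\ft}\le r_L^\kappa\tn\cdot^{a_\ft+\kappa}$, the map $\Psi$ is a $\frac12$-contraction of the unit ball for large $N$. This holds for both values of $L$.

Take $L=N-3$ and let $A$ be the fixed point. Then $U=h+A$ has trace $\psi$, and it is a solution wherever $\omega^L=1$, hence up to a time beyond $\ell_{N-2}$. By (N5) and \eqref{e:gain},
\begin{equation}\label{e:layer}
\|\CR A\|_{(0,\ell_n)}\le C(M)\,r_n^\kappa\qquad\text{for }n\ge N-2\;.
\end{equation}
Indeed, if $a_\ft<0$, each test function in the definition of the norm lives on boundedly many $B_m$ and has scale $O(r_m)$. If $a_\ft>0$, increments between points that do not share a $B_m$ are controlled by the bound $|\partial^k\CR A_\ft|\le C(M)r_m^{a_\ft+\kappa-|k|}$ on $B_m$, for $|k|<a_\ft$. So $\|u\|_{(0,\ell_{N-2})}\le C_0M$ for large $N$.

\emph{Uniqueness.} Let $U$ be any solution with the stated properties, and now take $L=N-1$. By Lemma~\ref{l:interior}, $\sN_{r_n}(U;B_n)\le M'$ for all $n\ge L$, where $M'$ depends only on $M$ and $K$. Hence $A_0=\CP^\sharp F(U)$ lies in the unit ball for large $N$. By \eqref{e:rep}, $h+A_0=U$ on $(0,\ell_N)$.

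Whenever $h+A=U$ on $(0,\ell_N)$, the same identity with $f=F(h+A)$ shows that $h+\Psi(A)=U$ there. The iterates $\Psi^j(A_0)$ converge to the fixed point of $\Psi$, which does not depend on $U$. So $U$ is determined on $(0,\ell_N)$, and Lemma~\ref{l:unique} determines it afterwards.

\emph{Continuity.} We have $e^{t\LL}\psi_k\to e^{t\LL}\psi$ in $\CC^\infty$ on compact sets of positive times. By Lemma~\ref{l:sharp}, each Picard iterate converges locally. By uniform contraction, so does the fixed point. Proposition~\ref{p:cont}(b) extends the convergence to $(0,T)$, and \eqref{e:layer} controls the layer near $t=0$ uniformly in $k$.
\end{proof}

The theorem holds with any time in place of the origin. It follows that \emph{a solution is determined by its reconstruction}. Indeed, two solutions on $J$ with the same reconstruction have the same trace at every $t_0\in J$. They therefore agree on $(t_0,t_0+\ell_{N-2})$, with $N$ locally uniform in $t_0$.

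\subsection{Smooth models}

\begin{lemma}\label{l:smooth}
For the model $Z_\eps$, reconstruction is a bijection from the solutions on $J$ onto the smooth solutions of \eqref{e:ren} on $J$.
\end{lemma}

\begin{proof}
For a smooth model, $\CR Y(z)=(\Pi_zY(z))(z)$. Hence
\[
\CR Y(\bar z)-(\Pi_zY(z))(\bar z)=\big(\Pi_{\bar z}(Y(\bar z)-\Gamma_{\bar zz}Y(z))\big)(\bar z)=O(|z-\bar z|^{\gamma_\ft})
\]
for $Y\in\CD^{\gamma_\ft}$, since only degrees $\le0$ contribute. As $\Pi_zY(z)$ is smooth, $\CR$ is bounded from $\CD^{\gamma_\ft}$ to $\CC^{\gamma_\ft}$, with a constant that depends on $\eps$.

By (F4), the reconstruction of a solution solves \eqref{e:ren}. Since $M_\eps F$ obeys the subcritical rule $R$, the function $F^\eps_\ft$ depends only on variables $u_o$ with $a_o\wedge0>a_\ft-\beta$. Each application of the interior Schauder estimate thus gains a fixed amount of regularity, and $u$ is smooth. Injectivity was shown above.

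Conversely, let $v$ be a smooth solution and let $t_0\in J$. Let $\tilde\CP f$ be $\CP f$ minus the jet of $\CR\CP f$. The operator $\tilde\CP$ is causal and bounded from $\CD^{\gamma_\ft-\beta}$ to $\CD^{\gamma_\ft}$. These are the only properties of $\CP$ used in Lemmas~\ref{l:P} and~\ref{l:fix}. So, for small $r$, there is $U\in\CU(I_r(t_0))$ with
\[
U=v+\tilde\CP[\omega_rF(U)]\;.
\]
Then $\CR U=v$, and $U-\CI F(U)$ is $\bar\CT$-valued on $I_{r/2}(t_0)$. By (F4), $\CR F(U)=F^\eps(\mathbf v)=(\partial_t-\LL)v$ there. So $U$ is a solution on $I_{r/2}(t_0)$. These local solutions agree on overlaps, by injectivity.
\end{proof}

\subsection{Switching on the nonlinearity}

Fix a smooth $\vartheta$ with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta=1$ on $[-\frac12,\infty)$. Let $\chi_\lambda(t)=\vartheta(t/\lambda^\beta)$. For $\psi\in\CC^\gamma$, set
\[
E_\psi=\sum_{n\ge0}\chi_{r_n}'(t)\,e^{t\LL}\,\sD^0_n\psi\;.
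\]
The $n$-th term is supported in $[-\ell_n,-\ell_n/2]$, and its $k$-th derivatives are $O(r_n^{\gamma_\ft-\beta-|k|})$. Hence $\psi\mapsto E_\psi$ is bounded into $\bigoplus_\ft\CC^{\gamma_\ft-\beta}$. The jet of $E_\psi$ vanishes outside $(-1,0)$, and $G*E_\psi=e^{t\LL}\psi$ for $t\ge0$. By Proposition~\ref{p:cont}, the problem
\begin{equation}\label{e:switch}
\sL U=\chi_\lambda F(U)+E_\psi\;,\qquad U=0\text{ for }t<-1\;,
\end{equation}
has a unique maximal solution $U^{\lambda,\psi}$, with a lifetime $T$. At positive times it solves $\sL U=F(U)$.

\begin{proposition}\label{p:switch}
\begin{enumerate}[label=\upshape(\alph*)]
\item One has $T>0$ if $\lambda$ is small enough in terms of $\|\psi\|_{\CC^\gamma}$ and $K$.
\item Whether $T>0$, and the values of $U^{\lambda,\psi}$ at negative times, are determined by the model at negative times.
\item If $\sL U=F(U)$ on an open interval $J\ni0$, then for every small $\lambda$ there is $\psi\in\CC^\gamma$ such that $U^{\lambda,\psi}=U$ on $J\cap[0,\infty)$.
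\end{enumerate}
\end{proposition}

\begin{proof}
Let $r=2\lambda$, and centre the cutoffs at $0$. For (a), note that $\sN_r(\CP E_\psi;I_r)\lesssim\|\psi\|_{\CC^\gamma}$ by (F3) and (N1). Apply Lemma~\ref{l:fix} with $V=\CP E_\psi$ and $\sF=\chi_\lambda F$. Since $\omega_r\chi_\lambda=\chi_\lambda$ for $t<\lambda^\beta$, this solves \eqref{e:switch} up to time $\lambda^\beta$.

For (b), the notion of solution on $(-\infty,0)$ involves only the model at negative times. By Proposition~\ref{p:cont}(a), $T>0$ exactly when the solution exists on $(-\infty,0)$ and $\|u\|_{(-2,0)}<\infty$.

For (c), consider elements $D$ of the unit ball of $[\,\cdot\,]_{r;I_r}$ that vanish for $t\ge0$. Put
\[
Y=U-\CP[\omega_r\chi_\lambda F(U+D)]\;.
\]
Then $\sL Y=0$ on $(0,\lambda^\beta)$. So $Y$ is the jet of $e^{t\LL}\psi$ on $[0,\lambda^\beta)$, for some $\psi$ with $\|\psi_\ft\|_{\CC^{\gamma_\ft}}\lesssim\tn{Y_\ft}_{1;I_r}$. The difference $\CP E_\psi-Y$ vanishes on $[0,\lambda^\beta)$. Hence $D'=\mathbf 1_{t<0}(\CP E_\psi-Y)$ belongs to $\CU(I_r)$. By (N3), (F3), (N2) and Lemma~\ref{l:F},
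\[
\tn{D'_\ft}_{r;I_r}\lesssim r^{\gamma_\ft}\tn{Y_\ft}_{1;I_r}\lesssim r^{\gamma_\ft}+r^{a_\ft+\kappa}\;,
\]
with constants that depend on $U$. In the same way, $D\mapsto D'$ has Lipschitz constant $O(r^\kappa)$. So it has a fixed point for small $r$. At this fixed point,
\[
U+D=\CP[\omega_r\chi_\lambda F(U+D)+E_\psi]\qquad\text{on }I_r\cap\{t<\lambda^\beta\}\;.
\]
The right-hand side solves \eqref{e:switch} up to time $\lambda^\beta$ and equals $U$ on $[0,\lambda^\beta)$. Lemma~\ref{l:unique} concludes the proof.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $K$ be one plus the norm of $Z$ on a fixed neighbourhood of $t=0$. Let $N_*(M)$ be the corresponding threshold in Theorem~\ref{t:path}, and let $\CS_N(\psi)$ be the reconstruction of the maximal solution for $Z$. By uniqueness, it does not depend on $M$. Then (i) follows from Theorem~\ref{t:path} and Proposition~\ref{p:cont}(a).

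With probability tending to one, $Z_\eps$ is also bounded by $K$. On that event, Theorem~\ref{t:path} and Lemma~\ref{l:smooth} give the existence and uniqueness of $u_\eps$. The convergence \eqref{e:conv} follows from continuity in the model, by passing to almost surely convergent subsequences. This proves (ii).

For (iii), take $M\ge1$ with $M\ge C_1\sup_k\|v_k\|_{(0,\delta)}$, and take $N\ge N_*(M)$ with $\ell_{N-2}<\delta$. By \eqref{e:trbound} and Lemma~\ref{l:smooth}, for large $k$ the function $v_k$ is the solution of Theorem~\ref{t:path} with model $Z_{\eps_k}$ and datum $\psi_k=\Tr_Nv_k$. The $\psi_k$ converge to $\Tr_Nv$ as distributions. This holds mode by mode if $a_\ft<0$, and by the Arzel\`a--Ascoli theorem if $a_\ft>0$. Hence $v_k$ converges to $\CS_N(\Tr_Nv)$ up to its lifetime $T$. Since $\|v\|_{(0,\delta)}<\infty$, the blow-up criterion gives $T>\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cauchy}]
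Let $U$ and $U_\eps$ be the maximal solutions of \eqref{e:switch} for $Z$ and $Z_\eps$, and let $\Omega_{\lambda,\psi}=\{T>0\}$. If $T_\eps>0$, set
\begin{equation}\label{e:theta}
\Theta_\eps(\lambda,\psi)=u_\eps(0)-\psi=\big(G*\CR[\chi_\lambda F(U_\eps)]\big)(0)\;.
\end{equation}
Otherwise set $\Theta_\eps=0$. The kernels are causal, so $Z_\eps$ at negative times is determined by $\xi^\eps$ at negative times. Proposition~\ref{p:switch} then gives (i) and the claims about negative times.

The function $u_{\eps,\ft}$ is of class $\CC^{\gamma_\ft}$ across $t=0$. By Lemma~\ref{l:smooth}, it is the maximal classical solution of \eqref{e:ren} with initial value $\psi+\Theta_\eps$. The convergence in (ii) and the statements in (iii) follow from Proposition~\ref{p:cont}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:memory}]
Let $\mathcal G$ be generated by $\mathbf 1_{T>t_2}$, $\mathbf 1_{T>t_2}u|_{(t_1,t_2)}$ and $\xi|_{(t_1,\infty)}$. Take a second copy of the whole construction, marked by primes, which is conditionally independent of the first given $\mathcal G$. Pass to a sequence $\eps_k$ along which both families of models converge almost surely, and fix $t_*\in(t_1,t_2)$.

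On $\{T>t_2\}$ and for large $k$, the function $u'_{\eps_k}$ solves, after time $t_*$, the equation \eqref{e:ren} driven by $\xi^{\eps_k}$. Near $t_*$ it converges to $u'=u$ in the norm $\|\cdot\|_J$. By Theorem~\ref{t:main}(iii) with origin $t_*$, it converges to $u$ on $(t_*,T)$. So $u=u'$ on $(t_1,T\wedge T')$, and the blow-up criterion forces $T=T'$. A random variable that equals its conditionally independent copy is $\mathcal G$-measurable up to null sets.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{p:counter}}\label{s:counter}

We take $\LL=\Delta-1$ and add the compensating linear terms to $F$. With $|\fl|=-3-\kappa$, subcriticality holds for $(a_v,a_w,a_y)=(\frac12,-1-3\kappa,-7\kappa)$. Every non-vanishing tree with an edge has degree at least $-2-2\kappa$, which gives Assumptions~2.15 and~2.16 of \cite{BCCH}.

Give $v$ and $w$ weight one and $y$ weight two. The recursive definition of $\Upsilon^F$ shows that $\Upsilon^F_\ft[\tau]$ is homogeneous of the weight of $\ft$. If $\tau$ has negative degree, it contains a noise. In that case $\Upsilon^F_v[\tau]=0$, and every monomial of the other two components has a factor $\partial^pv$. Whatever the constants are, the renormalised system therefore has the form
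\begin{gather*}
\partial_tv=\Delta v\;,\qquad\partial_tw=\Delta w+v\xi^\eps+\sum_pc_p\,\partial^pv\;,\\
\partial_ty=\Delta y+w^2+\sum_{p,q}\big(c'_{pq}\,\partial^pv\,\partial^qw+c''_{pq}\,\partial^pv\,\partial^qv\big)\;.
\end{gather*}
This system is triangular, and its solutions are global.

With initial value $(b,0,0)+\Theta_\eps$, the component $v$ is $b$ plus a function that does not depend on $b$. The component $w$ is affine in $b$, with slope $Y=X_\eps+c_0t$, where $X_\eps=G_0*(\mathbf 1_{t>0}\xi^\eps)$ and $G_0$ is the heat kernel. The component $y$ is quadratic in $b$, and its leading coefficient $y_2$ solves
\[
\partial_ty_2=\Delta y_2+Y^2+\sum_qc'_{0q}\,\partial^qY+c''_{00}\;,\qquad y_2(0)=0\;.
\]
In particular, $y_2$ does not depend on $\Theta_\eps$. It is a fixed linear combination of the three solutions with $b\in\{-1,0,1\}$.

Fix $\delta>0$ and $\phi\in\CC_c^\infty((0,\delta))$ with $\int\phi=1$ and $\int t^j\phi(t)\,dt=0$ for $j=1,2,3$. Let
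\[
W_\eps=\iint\phi(t)\,y_2(t,x)\,dx\,dt\;,\qquad q_\eps(s)=\mathbf E\,X_\eps(s,0)^2\;.
\]
The expectation of $\int y_2(t,x)\,dx$ equals $\int_0^tq_\eps$ plus a linear combination of $t$, $t^2$ and $t^3$. Put $\Phi(s)=\int_s^\delta\phi$. Then $\int_0^\delta\Phi=0$, and so
\[
\mathbf E\,W_\eps=-\int_0^\delta\Phi(s)\big(q_\eps(\delta)-q_\eps(s)\big)\,ds\;.
\]

Since $\rho\ge0$ and $G_0\ge0$, the function $q_\eps$ is nondecreasing. Locally uniformly in $s\in(0,\delta]$,
\[
q_\eps(\delta)-q_\eps(s)\to\int_s^\delta G_0(2s',0)\,ds'\ge c\Big(\frac1s-\frac1\delta\Big)\;,
\]
because the difference involves $G_0$ only at times bounded away from zero. As $\Phi=1$ near $s=0$, Fatou's lemma gives $\mathbf E\,W_\eps\to-\infty$.

The variable $W_\eps$ lies in the sum of the Wiener chaoses of order at most two. By hypercontractivity and the Paley--Zygmund inequality, there is a universal $c_*>0$ with
\[
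\mathbf P\big(|W_\eps|\ge\tfrac12|\mathbf E\,W_\eps|\big)\ge c_*\;.
\]
Suppose that the three solutions converge up to an almost surely positive time $T$. Choose $\delta$ with $\mathbf P(T\le\delta)<c_*$. Then $W_\eps$ converges in probability on $\{T>\delta\}$, which contradicts the last display.\qed

\section{Symbolic index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Section\\
\midrule
$\beta$, $r_n$, $\ell_n$ & Order of $\LL$, dyadic lengths, dyadic times & 2.1\\
$I_r$, $\omega_r$, $\omega^n$ & Time strips and cutoffs & 2.1\\
$a_\ft$, $\|\cdot\|_J$ & Subcritical exponents and their space-time norm & 2.2\\
$\Tr_N$, $\|\cdot\|_N$ & Averaged trace and norm on data & 2.3\\
$\CU$, $\tilde\CU$, $\sL$ & Spaces of modelled distributions and abstract operator & 3.1\\
$\tn\cdot_{r;J}$, $\sN_r$, $[\,\cdot\,]_{r;J}$ & Norms at scale $r$ & 3.2\\
$\CP^\sharp$ & Integration with vanishing trace & 5.1\\
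$\chi_\lambda$, $E_\psi$ & Switching function and source producing $\psi$ & 5.4\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
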